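\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{Ramanujan complexes and topological overlapping: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kaufman, Kazhdan and Lubotzky found the first topological expanders of dimension $2$ and bounded degree: the $2$-skeletons of the $3$-dimensional Ramanujan complexes. Their proof and its later simplifications rest on a cofilling inequality, which is derived from $2$-cochains of the $3$-dimensional complex and from coboundary expansion of its links. We give a short, elementary proof that needs none of these. We show that a connected $2$-dimensional complex whose links have normalized second eigenvalue at most $1/6$ has the topological overlapping property, with constant $1/504$. This also covers the $2$-dimensional Ramanujan complexes themselves, over large residue fields.
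\end{abstract}

\section{Introduction}\label{sec:intro}

The many uses of expander graphs~\cite{HLW} have led to a search for their counterparts among simplicial complexes, and several inequivalent notions are now studied~\cite{Lub}. This paper concerns the one introduced by Gromov~\cite{Gromov}, in dimension two.

Complexes are finite, apart from buildings, and are identified with their geometric realizations. Faces are closed, and $X(i)$ is the set of $i$-dimensional faces of $X$. A $2$-dimensional complex is \emph{pure} if each vertex and each edge lies in a triangle. The \emph{link} $X_v$ of a vertex $v$ is then the graph with an edge $xy$ for each triangle $vxy$.

\begin{definition}
A pure $2$-dimensional complex $X$ has the \emph{$\mu$-topological overlapping property} if, for each continuous $f:X\to\R^2$, some point of the plane lies in $f(\tau)$ for at least $\mu|X(2)|$ triangles $\tau$. Complexes that share one constant $\mu>0$ form a family of \emph{topological expanders}.
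\end{definition}

For complete complexes and affine maps this is the theorem of Boros and F\"uredi~\cite{BF}, extended to all dimensions by B\'ar\'any~\cite{Barany}. Gromov treated continuous maps, and asked whether the vertex degrees in an infinite family of topological expanders can stay bounded. Kaufman, Kazhdan and Lubotzky~\cite{KKL1,KKL2} showed that they can. Here is their main theorem, with explicit constants added.

\begin{thm}\label{thm:main}
Let $q\ge 49$ be a prime power, and let $\{Y_n\}$ be the non-partite $3$-dimensional Ramanujan complexes of~\cite{LSV1,LSV2}, which are quotients of the Bruhat--Tits building of $PGL_4(\F_q((t)))$. Their $2$-skeletons $X_n$ form an infinite family of topological expanders in which each vertex lies in $O(q^5)$ faces. Each $X_n$ has the $\frac1{504}$-topological overlapping property.
\end{thm}

The earlier proofs pass through Gromov's criterion, in the form proved by Dotterrer, Kaufman and Wagner~\cite{DKW}. It requires a \emph{cofilling inequality}: every small $2$-coboundary must be the coboundary of a small $1$-cochain. This is the hard part. In~\cite{KKL2} it comes from an isoperimetric inequality for $2$-cochains of $Y_n$, which depends in turn on coboundary expansion of the $2$-dimensional spherical building~\cite{Gromov,LMM}. The method was extended by Oppenheim~\cite{Opp0}, Evra and Kaufman~\cite{EK}, and Kaufman and Mass~\cite{KM}. The simplest version we know is that of Dikstein and Dinur~\cite{DD}. It still needs the third dimension, coboundary expansion of the links, and a local correction algorithm.

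Our observation is that the cofilling inequality can be dropped. The only $2$-coboundaries that have to be cofilled are those attached to points of the plane. Move such a point in from infinity, in small steps, and carry a cofilling along. Each step enlarges the cofilling only slightly, and an easy inequality for \emph{small} $1$-cochains shrinks it again. That inequality uses only the eigenvalues of the links, so we obtain the following.

\begin{thm}\label{thm:spectral}
Let $X$ be a connected pure $2$-dimensional complex. Suppose that the simple random walk on each link $X_v$ has second largest eigenvalue at most $1/6$. Then $X$ has the $\frac1{504}$-topological overlapping property.
\end{thm}

Theorem~\ref{thm:main} follows by computing the spectrum of a projective plane. So does the next statement, which Gromov proposed~\cite[p.~422]{Gromov} and which was left open in~\cite{KKL1,KKL2}.

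\begin{cor}\label{cor:dim2}
For every prime power $q\ge37$, the $2$-dimensional Ramanujan complexes obtained from $PGL_3(\F_q((t)))$ have the $\frac1{504}$-topological overlapping property.
\end{cor}

All proofs are given in full, including the topological part. From the literature we take only the existence of the complexes and the description of their links. We do not use the Ramanujan bound on their eigenvalues. We do not reprove the cofilling inequality, or the statement of~\cite{KKL1} on coboundary expansion that is conditional on Serre's conjecture; neither is part of Theorem~\ref{thm:main}.

Several ingredients are borrowed. Section~\ref{sec:overlap} follows Gromov's argument as presented in~\cite{DKW} and, for the plane, by Yehudayoff~\cite{Yeh}; the new point is the induction in Step~1. Lemma~\ref{lem:trickle} is Oppenheim's trickling down theorem~\cite{Opp1}. Section~\ref{sec:iso-proof} shortens the argument for $1$-cochains in~\cite[Section~VI]{KKL1}. As in~\cite{DD}, it uses a second moment instead of dividing the vertices into thin and thick ones. Two further lines of work are close in spirit. Oppenheim~\cite{Opp2} derived overlapping for affine maps from spectral gaps of links. Bader and Sauer~\cite{BS1} derived a Riemannian waist inequality in codimension two from property~$(T)$; the analogous statement on topological overlapping is formulated in their survey~\cite{BS2}.

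\section{Cochains and spectral expansion}\label{sec:cochains}

Let $X$ be a pure $2$-dimensional complex. Let $C^i$ be the space of functions $X(i)\to\F_2$, which we also regard as subsets of $X(i)$. The coboundary $\delta\alpha\in C^{i+1}$ of $\alpha\in C^i$ consists of the $(i+1)$-faces that contain an odd number of members of $\alpha$. We have $\delta\delta=0$, and $\delta\one=0$ for the set $\one\in C^0$ of all vertices.

Throughout, $(u,v,w)$ is a uniformly random triangle of $X$ with a uniformly random order on its vertices. For $\alpha$ in $C^0$, $C^1$ or $C^2$, we put respectively
\[
\|\alpha\|=\Pr[u\in\alpha],\qquad \|\alpha\|=\Pr[uv\in\alpha],\qquad \|\alpha\|=\Pr[uvw\in\alpha].
\]
This norm satisfies the triangle inequality. By purity, it vanishes only at $0$.

Consider a finite graph with positive edge weights and no isolated vertices. Let $(x,y)$ be a random oriented edge, chosen with probability proportional to its weight. The random walk operator $A\phi(x)=\E[\phi(y)\mid x]$ acts on real functions, fixes the constants, and is self-adjoint for the inner product $\E[\phi(x)\psi(x)]$. Call the graph a \emph{$\lambda$-expander} if all eigenvalues of $A$ on the functions of mean zero are at most $\lambda$. Subtracting from $\phi$ its mean, we see that in a $\lambda$-expander
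\begin{equation}\label{eq:exp}
\E[\phi(x)\phi(y)]\le\lambda\,\E[\phi(x)^2]+(1-\lambda)\,\big(\E\phi(x)\big)^2
\qquad\text{for every real }\phi .
\end{equation}

By \emph{the graph of $X$} we mean its $1$-skeleton, weighted so that the random oriented edge is $(u,v)$. Links carry equal weights on their edges. Thus, conditioned on $v$, the pair $(u,w)$ is the random oriented edge of $X_v$.

\begin{lemma}[Oppenheim~\cite{Opp1}]\label{lem:trickle}
If $X$ is connected and all its links are $\lambda$-expanders, with $0\le\lambda<1$, then the graph of $X$ is a $\frac{\lambda}{1-\lambda}$-expander.
\end{lemma}

\begin{proof}
Let $A\phi=\nu\phi$, where $\phi$ has mean $0$ and mean square $1$. Connectivity gives $\nu<1$. The mean of $\phi$ on $X_v$ is $\nu\phi(v)$. Applying \eqref{eq:exp} in $X_v$ and averaging over $v$, we get
\[
\nu=\E[\phi(u)\phi(w)]\le\lambda+(1-\lambda)\nu^2 .
\]
That is, $\nu(1-\nu)\le\lambda(1-\nu^2)$. Dividing by $1-\nu$ gives $\nu\le\lambda(1+\nu)$.
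\end{proof}

\section{Topological overlapping}\label{sec:overlap}

The following criterion puts no condition on $1$-cochains of large norm.

\begin{thm}\label{thm:criterion}
Let $X$ be a pure $2$-dimensional complex with the following two properties.
\begin{description}
\item[$(I_0)$] If $\beta\in C^0$ and $\|\beta\|\le\frac12$, then $\|\beta\|\le2\|\delta\beta\|$.
\item[$(I_1)$] If $\alpha\in C^1$ and $\|\alpha\|\le\frac1{24}$, then $\|\alpha+\delta\beta\|\le10\|\delta\alpha\|$ for some $\beta\in C^0$.
\end{description}
Then $X$ has the $\mu$-topological overlapping property with $\mu=\frac1{504}$.
\end{thm}

\begin{proof}
Suppose that $f:X\to\R^2$ is continuous and that every point lies in fewer than $\mu|X(2)|$ of the sets $f(\tau)$, $\tau\in X(2)$. Then there is $\rho>0$ such that every disc of radius $\rho$ meets fewer than $\mu|X(2)|$ of them. Otherwise, take offending discs with radii tending to $0$. Along a subsequence, they meet the same sets $f(\tau)$ and their centres converge, and the limit lies in all these compact sets.

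After scaling and translating $f$, we may assume that $\rho=2$ and that $f(X)\subseteq[1,N-1]^2$ for an integer $N$. Divide $K=[0,N]^2$ into unit squares. The \emph{cells} of this grid are its points $p$, its edges $e$ and its squares $s$.

\medskip\noindent\emph{The cochains of the grid.}
Cut the edges of $X$ into pieces whose images have diameter less than $\frac12$. Send each endpoint of a piece to a generic point at distance less than $\frac12$ from its image under $f$, and extend affinely over the pieces. This gives a polygonal map $g$ from the $1$-skeleton of $X$ to the interior of $K$, with $|g-f|<1$. Here generic means that no endpoint lands on a grid line and no piece passes through a grid point. Define
\begin{align*}
\Phi(s)&=\{x\in X(0): g(x)\in s\},\\
\Phi(e)&=\{xy\in X(1): \text{the path $g(xy)$ crosses $e$ an odd number of times}\},\\
\Phi(p)&=\{\tau\in X(2): \text{the loop $g(\partial\tau)$ has odd winding number about $p$}\}.
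\end{align*}
A path crosses $\partial s$ an odd number of times if and only if exactly one of its ends lies in $s$. The winding number of a loop about a moving point changes by $\pm1$ at each crossing. Hence
\begin{equation}\label{eq:chain}
\delta\Phi(s)=\sum_{e\subset s}\Phi(e),\qquad\qquad
\delta\Phi(e)=\Phi(p)+\Phi(p')\quad\text{for }e=pp'.
\end{equation}
Since $g$ takes values in the interior of $K$, we have $\sum_s\Phi(s)=\one$, and $\Phi(c)=0$ for every cell $c\subset\partial K$. Moreover,
\begin{equation}\label{eq:small}
\|\Phi(c)\|\le\mu\qquad\text{for every cell }c.
\end{equation}
To see this, note that if a face $\sigma$ belongs to $\Phi(c)$, then $f(\sigma)$ is at distance less than $1$ from $c$. This is clear for vertices and edges. If a triangle $\tau$ has $f(\tau)$ at distance at least $1$ from $p$, then the straight-line homotopy from $g(\partial\tau)$ to $f(\partial\tau)$ avoids $p$. The latter loop contracts in $f(\tau)$, so the winding number is $0$ and $\tau\notin\Phi(p)$. Therefore, whenever $u$, $uv$ or $uvw$ belongs to $\Phi(c)$, the set $f(uvw)$ meets the disc of radius $2$ about the centre of $c$. This has probability less than $\mu$, which proves \eqref{eq:small}.

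\medskip\noindent\emph{Step 1: points.}
We construct $\alpha_p\in C^1$ with
\[
\delta\alpha_p=\Phi(p),\qquad \|\alpha_p\|\le10\mu,
\]
by induction on the distance from $p$ to $\partial K$. For $p\in\partial K$, take $\alpha_p=0$. Otherwise, let $e=pp'$ be a grid edge with $p'$ closer to $\partial K$. By \eqref{eq:chain} and \eqref{eq:small}, the cochain $\alpha=\alpha_{p'}+\Phi(e)$ satisfies $\delta\alpha=\Phi(p)$ and $\|\alpha\|\le11\mu<\frac1{24}$. So $(I_1)$ provides a cochain $\alpha_p=\alpha+\delta\beta$ of norm at most $10\|\Phi(p)\|\le10\mu$, and it has the same coboundary as $\alpha$.

\medskip\noindent\emph{Step 2: edges.}
For each grid edge $e=pp'$, put $z_e=\Phi(e)+\alpha_p+\alpha_{p'}$. Then $\delta z_e=0$ and $\|z_e\|\le21\mu=\frac1{24}$. By $(I_1)$, we have $z_e=\delta\beta_e$ for some $\beta_e\in C^0$. Adding $\one$ if necessary, we may assume that $\|\beta_e\|\le\frac12$, and then $(I_0)$ gives $\|\beta_e\|\le2\|z_e\|\le\frac1{12}$. If $e\subset\partial K$, then $z_e=0$ and so $\beta_e=0$.

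\medskip\noindent\emph{Step 3: squares.}
For each square $s$, put $\gamma_s=\Phi(s)+\sum_{e\subset s}\beta_e$. Each corner of $s$ lies on two of its sides, so
\[
\delta\gamma_s=\sum_{e\subset s}\big(\Phi(e)+z_e\big)=\sum_{pp'\subset s}(\alpha_p+\alpha_{p'})=0 .
\]
Also $\|\gamma_s\|\le\mu+\frac4{12}<\frac12$, so $\gamma_s=0$ by $(I_0)$. Summing over all squares gives
\[
\one=\sum_s\Phi(s)=\sum_s\sum_{e\subset s}\beta_e=0,
\]
since an interior edge occurs twice and a boundary edge has $\beta_e=0$. This is a contradiction.
\end{proof}

\section{Isoperimetric inequalities and Ramanujan complexes}\label{sec:ramanujan}

Let $S_r$ be the flag complex of $\F_q^r$. Its vertices are the nonzero proper subspaces, and its faces are the chains under inclusion. The Ramanujan complexes of dimension $d$ are finite simplicial complexes covered by the Bruhat--Tits building of $PGL_{d+1}(\F_q((t)))$. We need only two facts about them; see~\cite{LSV1,LSV2} and~\cite[Section~IV]{KKL1}.
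\begin{description}
\item[$(A)$] For $d=3$ and fixed $q$, there are infinitely many non-partite ones.
\item[$(B)$] Like the building, they are connected, and the link of every vertex is isomorphic to $S_{d+1}$.
\end{description}

\begin{lemma}\label{lem:links}
With equal weights on the edges, the graph $S_3$ is a $\frac1{\sqrt q}$-expander, and for $q\ge49$ the $1$-skeleton of $S_4$ is a $\frac16$-expander.
\end{lemma}

\begin{proof}
The graph $S_3$ is the $(q+1)$-regular incidence graph of a projective plane. Its incidence matrix $M$ satisfies $MM^{T}=qI+J$, where $J$ is the all-ones matrix. So the adjacency eigenvalues are $\pm(q+1)$, once each, and $\pm\sqrt q$. The second eigenvalue of the walk is $\frac{\sqrt q}{q+1}<\frac1{\sqrt q}$.

The complex $S_4$ is connected, pure and $2$-dimensional. The link of a subspace of dimension $1$ or $3$ is a copy of $S_3$. The link of a subspace of dimension $2$ is the complete bipartite graph $K_{q+1,q+1}$, which is a $0$-expander. For $q\ge49$, all these links are $\frac17$-expanders, so by Lemma~\ref{lem:trickle} the graph of $S_4$ is a $\frac16$-expander. Its weights are equal, because every edge of $S_4$ lies in $q+1$ triangles.
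\end{proof}

The isoperimetric inequalities we need hold whenever the links expand. We state them now and prove them in Section~\ref{sec:iso-proof}.

\begin{thm}\label{thm:iso}
A connected pure $2$-dimensional complex whose links are $\frac16$-expanders satisfies $(I_0)$ and $(I_1)$.
\end{thm}

\section{Proof of the main theorem}\label{sec:main-proof}

Theorem~\ref{thm:spectral} is the combination of Theorems~\ref{thm:iso} and~\ref{thm:criterion}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The family is infinite by $(A)$. By $(B)$, the complex $X_n$ is connected and pure, and its links are copies of the $1$-skeleton of $S_4$. These are $\frac16$-expanders by Lemma~\ref{lem:links}, so Theorem~\ref{thm:spectral} applies. Finally, $S_4$ has $O(q^4)$ vertices and $3(q^2+q+1)(q^3+q^2+q+1)$ edges. Hence each vertex of $X_n$ lies in $O(q^5)$ faces.
\end{proof}

Corollary~\ref{cor:dim2} follows in the same way: the links are copies of $S_3$, and $1/\sqrt q<1/6$ for $q\ge37$.

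\section{Proof of the isoperimetric inequalities}\label{sec:iso-proof}

Let $X$ be as in Theorem~\ref{thm:iso}. By Lemma~\ref{lem:trickle}, inequality \eqref{eq:exp} holds with $\lambda=\frac15$ in the graph of $X$, as well as in every link. Inside expectations, we read cochains as real functions with values $0$ and $1$.

\begin{proof}[Proof of $(I_0)$]
If $\|\beta\|\le\frac12$, then \eqref{eq:exp} gives
\[
\|\delta\beta\|=2\|\beta\|-2\,\E[\beta(u)\beta(v)]\ge\tfrac85\|\beta\|\big(1-\|\beta\|\big)\ge\tfrac45\|\beta\| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of $(I_1)$]
Replace $\alpha$ by a cochain of least norm among all $\alpha+\delta\beta$. This does not change $\delta\alpha$, and we still have $a:=\|\alpha\|\le\frac1{24}$. We must show that $\|\delta\alpha\|\ge a/10$. Put
\[
h(x)=\Pr[uv\in\alpha\mid v=x],\qquad m=\E[h(v)^2],\qquad b=\E[\alpha(vu)\alpha(vw)],
\]
so that $\E h(v)=a$. Adding $\delta\{x\}$ to $\alpha$ switches exactly the edges at $x$. Minimality therefore gives $h(x)\le\frac12$ for every vertex $x$.

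Let $k$ be the number of edges of $uvw$ that belong to $\alpha$. For $k=0,1,2,3$, the indicator that $k$ is odd is at least $k-k(k-1)$. Taking expectations,
\begin{equation}\label{eq:count}
\|\delta\alpha\|\ge3a-6b .
\end{equation}

On the link $X_v$, the function $x\mapsto\alpha(vx)$ has mean and mean square both equal to $h(v)$. Applying \eqref{eq:exp} there and averaging over $v$, we get
\begin{equation}\label{eq:local}
b\le\tfrac15a+\tfrac45m .
\end{equation}

Expanding $(1-2h(u))(1-2h(v))\ge0$ gives $h(u)+h(v)\le\frac12+2h(u)h(v)$. Also $m=\E[\alpha(uv)h(v)]=\E[\alpha(uv)h(u)]$. So, by \eqref{eq:exp} in the graph of $X$,
\[
2m=\E\big[\alpha(uv)\big(h(u)+h(v)\big)\big]\le\tfrac12a+2\,\E[h(u)h(v)]\le\tfrac12a+\tfrac25m+\tfrac85a^2 ,
\]
that is,
\begin{equation}\label{eq:global}
\tfrac45m\le\tfrac14a+\tfrac45a^2 .
\end{equation}

By \eqref{eq:local} and \eqref{eq:global}, we have $b\le\frac9{20}a+\frac45a^2$. Now \eqref{eq:count} and $a\le\frac1{24}$ yield
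\[
\|\delta\alpha\|\ge\tfrac3{10}a-\tfrac{24}5a^2\ge\tfrac1{10}a .\qedhere
\]
\end{proof}

\end{document}
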